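# Injective factors need not be hyperfinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every cardinal κ ≥ ℵ₂ we construct an injective II₁ factor of density character κ that is not generated by a directed family of finite-dimensional subalgebras. It does not even contain a weakly dense exact C\*-algebra. The bound ℵ₂ is optimal, and there are examples of every type other than I. We also give a metabelian group whose group factor is not hyperfinite. Finally, we construct a simple AF algebra that is not isomorphic to its opposite, answering a question of Farah and Hirshberg. All results are proved in ZFC. The methods come from Farah and Katsura's solution of Dixmier's problem.

## 1. Introduction

Murray and von Neumann [MvN] considered several notions of approximate finiteness for a II₁ factor M. Two of them are:

- **(B)** Every finite subset of M can be approximated arbitrarily well in ‖·‖₂ inside a finite-dimensional \*-subalgebra.
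- **(C)** M has an upward directed family of finite-dimensional \*-subalgebras with weakly dense union.

We call a von Neumann algebra *hyperfinite* if it satisfies (C). Its *density character* is the least cardinality of an infinite generating set. Hyperfinite algebras are injective. The problem considered here is whether the converse holds without a separability assumption.

### Previous results

- For II₁ factors with separable predual, (B) and (C) are equivalent [MvN]. Connes [C2] proved that they are equivalent to injectivity.
- Elliott [E] proved that injectivity is equivalent to (B) without separability.
- Suzuki [S, Proposition 4.2] proved that an injective II₁ factor of density character ℵ₁ has an increasing net of matrix subfactors with strongly dense union. In particular it is hyperfinite.
- For C\*-algebras and norm approximation, Farah and Katsura [FK] showed that the local and directed notions agree up to ℵ₁ and differ from ℵ₂ on.

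To my knowledge, the von Neumann algebra problem has remained open above ℵ₁. So has the weaker question of whether every injective factor contains a weakly dense nuclear C\*-algebra. The algebras of [FK] are nuclear, so their weak closures cannot be counterexamples to the latter.

### New results

We write ⊗ for the minimal tensor product and ⊗̄ for the von Neumann tensor product. An operator space S is *exact* if the natural map

$$(S\otimes B)/(S\otimes J)\longrightarrow S\otimes(B/J)$$

is isometric for every closed ideal J of a unital C\*-algebra B. This covers exact C\*-algebras, hence nuclear C\*-algebras and AF algebras of any size.

**Theorem 1.** For every cardinal κ ≥ ℵ₂ there is an injective II₁ factor M of density character κ with the following property. If S is an exact operator space and T: S → M is a complete contraction, then the image of the unit ball of S is not weakly dense in the unit ball of M.

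Consequently, for every nonzero von Neumann algebra W, the algebra M ⊗̄ W has no weakly dense exact C\*-subalgebra. In particular it is not hyperfinite.

Taking W to be an injective factor with separable predual gives injective, non-hyperfinite factors of each of the types II₁, II∞ and III_λ (0 ≤ λ ≤ 1). None of them is generated by a representation of a nuclear C\*-algebra.

Hyperfiniteness can also fail when a weakly dense nuclear subalgebra exists.

**Theorem 2.** For every κ ≥ ℵ₂ there is a metabelian ICC group G of cardinality κ such that L(G) is not hyperfinite.

With the theorems of Connes and Suzuki, this gives the exact threshold.

**Corollary.** For an infinite cardinal κ the following are equivalent.

1. κ ≤ ℵ₁.
2. Every injective II₁ factor of density character κ is hyperfinite.
3. Every injective II₁ factor of density character κ has a weakly dense exact C\*-subalgebra.
4. L(G) is hyperfinite for every amenable ICC group G of cardinality κ.

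Theorem 1 also bears on weak exactness. Ozawa [O, Theorem 2] proved that if M is weakly exact with separable predual, then id_M factors through normal unital completely positive maps M → S\*\* → M for some exact operator system S. He asked whether S can be taken to be a C\*-algebra and the second map a homomorphism. Our M is injective, hence weakly exact, but by Goldstine's theorem and Theorem 1 it has no such factorization. So separability cannot be dropped from Ozawa's theorem. We make no claim about the separable case of his question.

Our last result concerns a second problem. Assuming Jensen's diamond, Farah and Hirshberg constructed a simple nuclear C\*-algebra [FH1] and a hyperfinite II₁ factor [FH2] that are not isomorphic to their opposites. They asked in [FH1, §1] whether such a C\*-algebra can be constructed in ZFC.

**Theorem 3.** In ZFC there are a hyperfinite II₁ factor N and a simple unital AF algebra A, both of density character ℵ₁, such that N ≇ Nᵒᵖ and A ≇ Aᵒᵖ.

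The examples in [FH1, FH2] have further properties, such as having only inner automorphisms, which we do not claim.

### Method

The idea we take from [FK, §6] is to attach an algebra to each edge of a large complete graph, and to each vertex a unitary that acts on all adjacent edges. An approximant to such a unitary involves only countably many vertices. Among ℵ₂ vertices there are then two whose approximants do not involve each other.

Farah and Katsura conclude by using that an element close in norm to a unitary is invertible. This fails for ‖·‖₂. We instead *change the trace on the edge joining the two vertices*. The change preserves the quality of each approximation but alters the joint distribution of the two unitaries. For Theorem 1 we make the unitaries free, and then adapt Wassermann's proof that C\*(F₂) is not exact [W].

Theorem 3 uses the other device of [FK]: an isomorphism restricts to many separable subalgebras, and so preserves the way they fail to be complemented.

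## 2. Preliminaries

We write R for the hyperfinite II₁ factor with separable predual, τ for the tracial state of a finite factor, and 𝔼 for trace-preserving conditional expectations. Put ζ = e^{2πi/3}.

We use two standard facts. A tracial von Neumann algebra generated by a directed family of injective subfactors is an injective factor. An injective II₁ factor with separable predual is isomorphic to R [C2].

The following classical free-set lemma is [FK, Lemma 2.1].

**Lemma 4.** Let |X| ≥ ℵ₂. For each x ∈ X let $Y_x\subseteq X$ be a countable set containing x. Then there are x, y ∈ X with $x\notin Y_y$ and $y\notin Y_x$.

*Proof.* Take Z ⊆ X of size ℵ₁. Choose $x\notin\bigcup_{z\in Z}Y_z$, and then $y\in Z\setminus Y_x$. ∎

**Lemma 5.** If a II₁ factor M satisfies (B), there is a state φ on M ⊗ Mᵒᵖ with φ(a ⊗ bᵒᵖ) = τ(ab).

*Proof.* Let D ⊆ M be a finite-dimensional unital \*-subalgebra. The formula defines a state on D ⊗ Dᵒᵖ, namely a vector state of the left-right representation on L²(D). Composing with $\mathbb E_D\otimes\mathbb E_D^{\rm op}$ gives a state $\varphi_D$ on M ⊗ Mᵒᵖ.

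For z in the algebraic tensor product, (B) shows that φ(z) is a limit of numbers $\varphi_D(z)$. Hence |φ(z)| ≤ ‖z‖. Since φ(1) = 1, φ extends to a state. ∎

## 3. Proof of Theorem 1

### 3.1. The edge algebra

Let Γ = ⟨s, t | s³ = t³ = 1⟩. This group is residually finite and nonamenable. Let λ be its left regular representation. By Kesten's theorem [K],

$$m:=\|\lambda(s)+\lambda(s^{-1})+\lambda(t)+\lambda(t^{-1})\|<4. \tag{1}$$

Choose finite-index normal subgroups Γ₁ ⊇ Γ₂ ⊇ ⋯ with trivial intersection. Choose nonzero orthogonal projections $q_k\in R$ with sum 1, and unital embeddings $B(\ell^2(\Gamma/\Gamma_k))\subseteq q_kRq_k$. The sum of the regular representations of the groups $\Gamma/\Gamma_k$ is a homomorphism v: Γ → U(R) with

$$q_kv(g)=v(g)q_k,\qquad \tau(q_kv(g))=0\ \text{ for } g\notin\Gamma_k. \tag{2}$$

### 3.2. The factor

Let X be a linearly ordered set of cardinality κ. For Y ⊆ X, let [Y]² be the set of two-element subsets of Y.

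For each e = {x, y} ∈ [X]² with x < y, take a copy $(R_e,v_e,(q_{e,k})_k)$ of $(R,v,(q_k)_k)$, and put

$$v_{xy}=v_e(s),\qquad v_{yx}=v_e(t).$$

For each x ∈ X take a copy $Q_x$ of M₃(ℂ). We present it as the universal C\*-algebra on unitaries $c_x,d_x$ with $c_x^3=d_x^3=1$ and $c_xd_x=\zeta d_xc_x$.

For finite F ⊆ X define the finite factor

$$P_F=\Big(\bigotimes_{x\in F}Q_x\Big)\otimes\Big(\overline{\bigotimes_{e\in[F]^2}}R_e\Big).$$

It is isomorphic to R when |F| ≥ 2. For F ⊆ F′ define $j_{F',F}:P_F\to P_{F'}$ to be the identity on the factors $R_e$ with e ∈ [F]², and to satisfy

$$d_x\mapsto d_x,\qquad c_x\mapsto c_x\prod_{y\in F'\setminus F}v_{xy}\qquad(x\in F). \tag{3}$$

The unitaries $v_{xy}$ with x ∈ F and y ∈ F′∖F have cube 1. They lie in pairwise distinct tensor factors, none of which occurs in $P_F$. So the proposed images of $c_x,d_x$ satisfy the defining relations, commute for different x, and commute with $R_e$ for e ∈ [F]².

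Thus $j_{F',F}$ is a well-defined normal unital embedding. It preserves the trace because $P_F$ is a factor. Formula (3) gives $j_{F'',F'}\circ j_{F',F}=j_{F'',F}$.

Let M be the weak closure of the inductive limit in the GNS representation of its trace, and let $M_F\subseteq M$ be the image of $P_F$. For any Y ⊆ X, let $M_Y$ be the von Neumann algebra generated by the $M_F$ with F ⊆ Y finite. Each $M_Y$ is an injective factor.

In particular M is an injective II₁ factor. It satisfies (B), since it is generated by a directed family of copies of R. Its density character is κ: it is generated by κ such copies, and the images of the $d_x$ are orthonormal in L²(M).

Every a ∈ M is a ‖·‖₂-limit of a sequence $\mathbb E_{M_{F_n}}(a)$. Hence

$$\text{every }a\in M\text{ lies in }M_Y\text{ for some countable }Y\subseteq X. \tag{4}$$

Let $u_x\in M_{\{x\}}$ be the image of $c_x\in P_{\{x\}}$. Then $u_x^3=1$.

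### 3.3. Changing the trace on one edge

**Lemma 6.** Let x < y, and let u: Γ → U(M) be the homomorphism with $u(s)=u_x$ and $u(t)=u_y$. There are nonzero projections $p_k\in M$ such that:

- (a) $p_k$ commutes with $M_{X\setminus\{x\}}$ and $M_{X\setminus\{y\}}$, and hence with u(Γ).
- (b) $\tau(p_ka)=\tau(p_k)\tau(a)$ for all $a\in M_{X\setminus\{x\}}\cup M_{X\setminus\{y\}}$.
- (c) For each g ≠ 1, $\tau(p_ku(g))=0$ for all large k.

*Proof.* Put e = {x, y}, and let $p_k$ be the image of $q_{e,k}\in P_e$.

(a) Let F be a finite set omitting x or y, and let F′ = F ∪ e. By (3), $j_{F',F}(P_F)$ is generated by elementary tensors whose $R_e$-component is 1, $v_e(s)$ or $v_e(t)$. These commute with $q_{e,k}$ by (2).

(b) By (a), the functional $a\mapsto\tau(p_ka)/\tau(p_k)$ is a tracial state on each of the two algebras. Both are factors, so it equals τ on each.

(c) In $P_e$ the elements $u_x$ and $u_y$ are represented by $c_x\otimes v_e(s)$ and $c_y\otimes v_e(t)$. So u(g) is represented by $c(g)\otimes v_e(g)$ for some unitary $c(g)\in Q_x\otimes Q_y$. Therefore

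$$\tau(p_ku(g))=\tau(c(g))\,\tau(q_kv(g)),$$

which vanishes once $g\notin\Gamma_k$. ∎

### 3.4. The obstruction to exactness

Let S be exact and let T: S → M be a complete contraction. Suppose that T maps the unit ball of S onto a weakly dense subset of the unit ball of M.

By (1), m/4 < 1. So for every x ∈ X there are $a_x^+,a_x^-$ in the unit ball of S with

$$\operatorname{Re}\tau\big(T(a_x^+)u_x^*\big)>m/4,\qquad \operatorname{Re}\tau\big(T(a_x^-)u_x\big)>m/4. \tag{5}$$

By (4), choose a countable $Y_x\ni x$ with $T(a_x^\pm)\in M_{Y_x}$. Lemma 4 gives x < y such that

$$u_x,\ T(a_x^\pm)\in M_{X\setminus\{y\}},\qquad u_y,\ T(a_y^\pm)\in M_{X\setminus\{x\}}. \tag{6}$$

Take u and $p_k$ from Lemma 6 for this pair.

Let ρ: C\*(Γ) → Mᵒᵖ be the \*-homomorphism of the full group C\*-algebra given by $\rho(g)=(u(g)^*)^{\rm op}$. With φ as in Lemma 5, define states on M ⊗ C\*(Γ) by

$$\psi_k(z)=\tau(p_k)^{-1}\,\varphi\big((p_k\otimes1)\,(\mathrm{id}\otimes\rho)(z)\,(p_k\otimes1)\big).$$

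By Lemma 6(a),

$$\psi_k(a\otimes g)=\tau(p_k\,a\,u(g)^*)/\tau(p_k). \tag{7}$$

Let ψ be a weak\* cluster point of the sequence $(\psi_k)$.

By Lemma 6(c), ψ(1 ⊗ g) = 0 for g ≠ 1. So the restriction of ψ to 1 ⊗ C\*(Γ) is the canonical trace, which vanishes on

$$J=\ker\big(\lambda:C^*(\Gamma)\to C_r^*(\Gamma)\big).$$

By the Cauchy–Schwarz inequality, ψ vanishes on M ⊗ J. Thus ψ∘(T ⊗ id) is a contractive functional on S ⊗ C\*(Γ) that vanishes on S ⊗ J. Exactness of S gives

$$|\psi((T\otimes\mathrm{id})(z))|\le\|(\mathrm{id}\otimes\lambda)(z)\|\qquad(z\in S\otimes C^*(\Gamma)). \tag{8}$$

Now take

$$z=a_x^+\otimes s+a_x^-\otimes s^{-1}+a_y^+\otimes t+a_y^-\otimes t^{-1}.$$

By (6), (7) and Lemma 6(b), for every k the number $\psi_k((T\otimes\mathrm{id})(z))$ equals

$$\tau(T(a_x^+)u_x^*)+\tau(T(a_x^-)u_x)+\tau(T(a_y^+)u_y^*)+\tau(T(a_y^-)u_y).$$

By (5), the left side of (8) is therefore greater than m.

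For the right side, represent S ⊆ B(H) and let ξ ∈ ℓ²(Γ, H). The four coefficients of z are contractions, so for each h ∈ Γ,

$$\big\|\big((\mathrm{id}\otimes\lambda)(z)\xi\big)(h)\big\|\le\sum_{g\in\{s^{\pm1},\,t^{\pm1}\}}\|\xi(g^{-1}h)\|.$$

Applying (1) to the function h ↦ ‖ξ(h)‖ gives ‖(id ⊗ λ)(z)‖ ≤ m. This contradicts (8) and proves the first assertion.

For the second assertion, suppose that A ⊆ M ⊗̄ W is a weakly dense exact C\*-subalgebra. Choose a normal state f on W. The slice map id ⊗ f is normal and completely contractive, and it maps the unit ball of M ⊗̄ W onto that of M. By Kaplansky's density theorem, its restriction to A contradicts the first assertion.

Finally, a hyperfinite algebra has a weakly dense AF subalgebra, namely the norm closure of the directed union. So M ⊗̄ W is not hyperfinite. ∎

## 4. Proof of Theorem 2

### 4.1. The group

Let Λ be the group of affine maps q ↦ aq + b of ℚ, with a ≠ 0. It is countable, metabelian and ICC. In this section s and t denote the involutions q ↦ −q and q ↦ 1 − q. They generate an infinite dihedral group D ≅ ℤ/2 ∗ ℤ/2.

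Let X be linearly ordered of cardinality κ. Consider the full direct product $\prod_{e\in[X]^2}\Lambda_e$ of copies of Λ. For x ∈ X define an element $g_x$ of this product by

$$g_x(e)=\begin{cases}s&\text{if }x=\min e,\\ t&\text{if }x=\max e,\\ 1&\text{if }x\notin e.\end{cases}$$

For Y ⊆ X, let $G_Y$ be the subgroup generated by the $g_x$ with x ∈ Y and the $\Lambda_e$ with e ∈ [Y]². Put $G=G_X$.

The group G is metabelian and has cardinality κ. It is ICC: if g(e) ≠ 1, then g has infinitely many conjugates under $\Lambda_e$.

We identify elements of G with the corresponding unitaries of L(G). Every element of L(G) has countable Fourier support, so it lies in $L(G_Y)$ for some countable Y.

### 4.2. Two approximants

Suppose that L(G) is hyperfinite, and let 𝒜 be the union of a directed family witnessing this. By Kaplansky's theorem there are contractions $b_x\in\mathcal A$ with

$$\|b_x-g_x\|_2<1/4.$$

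Choose countable sets $Y_x\ni x$ with $b_x\in L(G_{Y_x})$. Take x < y as in Lemma 4, and put e = {x, y}.

We have $G=\Lambda_e\times H$, where H = {g ∈ G : g(e) = 1}. Since $y\notin Y_x$ and $x\notin Y_y$,

$$G_{Y_x}\subseteq\langle s\rangle\times H,\qquad G_{Y_y}\subseteq\langle t\rangle\times H.$$

The groups ⟨s⟩ and ⟨t⟩ are finite. Hence

$$b_x,g_x\in B_s:=C^*(s)\otimes L(H),\qquad b_y,g_y\in B_t:=C^*(t)\otimes L(H).$$

Both algebras lie in the C\*-algebra $B=C_r^*(D)\otimes L(H)\subseteq L(G)$.

### 4.3. A path of traces

As in [FK, Lemma 6.4], define representations of D for r ∈ [0, π/2] by

$$\pi_r(s)=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \pi_r(t)=\begin{pmatrix}\cos r&\sin r\\ \sin r&-\cos r\end{pmatrix}.$$

They extend to $C_r^*(D)$ because D is amenable. The homomorphisms $\pi_r\otimes\mathrm{id}:B\to M_2(L(H))$ depend point-norm continuously on r. Composing them with the normalized trace gives tracial states $\tau_r$ on B.

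Projections on a norm-continuous path are unitarily equivalent. So $\tau_r(p)$ is independent of r for every projection p ∈ B. The algebra $C^*(b_x,b_y)\subseteq B$ is finite-dimensional, and is therefore spanned by its projections. It follows that

$$\mu:=\tau_r(b_xb_yb_xb_y)$$

is independent of r.

The matrices $\pi_r(s)$ and $\pi_r(t)$ have trace zero, so $\tau_r=\tau$ on $B_s$ and on $B_t$. Thus $b_x-g_x$ and $b_y-g_y$ have 2-norm less than 1/4 with respect to every $\tau_r$. Replacing the four factors one at a time gives

$$|\mu-\tau_r((g_xg_y)^2)|<1.$$

An edge other than e contains at most one of x and y. Hence $(g_xg_y)^2=((st)^2,1)\in D\times H$, and

$$\tau_r((g_xg_y)^2)=\cos 2r.$$

Taking r = 0 and r = π/2 gives |μ − 1| < 1 and |μ + 1| < 1, which is impossible. ∎

## 5. Proof of Theorem 3

We combine the non-complemented subalgebras of [FK, §4] with Connes' obstruction, which he used to exclude anti-automorphisms in [C1]. Twisting along a cofinal sequence at limit stages follows a familiar pattern for almost free abelian groups [EM].

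### 5.1. Connes' obstruction

Let σ be an automorphism of a factor P whose class in Out(P) has order 3. Write σ³ = Ad w. Then σ(w) = γ(σ)w for a cube root of unity γ(σ), which depends only on the class of σ in Out(P). Connes [C3] constructed such an automorphism of R with γ(σ) = ζ. We fix one and call it σ.

Directly from the definition, for every such automorphism σ′ of P and every conjugate-linear multiplicative \*-automorphism θ of P,

$$\gamma(\sigma'^{-1})=\gamma(\sigma'),\qquad \gamma(\theta\sigma'\theta^{-1})=\overline{\gamma(\sigma')}. \tag{9}$$

We also fix η ∈ Aut(R) all of whose nonzero powers are outer, such as a Bernoulli shift. Recall that a tensor product of two automorphisms of factors is inner if and only if both are inner.

### 5.2. The construction

Call a subfactor P of a II₁ factor Q *complemented* if P and P′ ∩ Q generate Q. In that case P′ ∩ Q is a factor and Q = P ⊗̄ (P′ ∩ Q). Being complemented is transitive. If P is complemented in each member of an increasing family, it is complemented in the factor that the family generates.

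We construct an increasing chain $(N_\alpha)_{\alpha<\omega_1}$ of copies of R such that

$$N_{\beta+1}\text{ is complemented in }N_\alpha\text{ whenever }\beta<\alpha. \tag{10}$$

Put $N_0=N_1=R$ and $N_{\alpha+2}=N_{\alpha+1}\mathbin{\bar\otimes}R$. At a nonzero limit ordinal α, let $N_\alpha$ be the tracial closure of $\bigcup_{\beta<\alpha}N_\beta$. These steps preserve (10). It remains to define $N_{\alpha+1}$ for a nonzero limit α.

Choose successor ordinals α₀ < α₁ < ⋯ with supremum α. Put

$$K_0=N_{\alpha_0},\qquad K_n=N_{\alpha_{n-1}}'\cap N_{\alpha_n}\quad(n\ge1).$$

By (10), each $K_n$ is a factor and $N_{\alpha_n}=K_0\mathbin{\bar\otimes}\cdots\mathbin{\bar\otimes}K_n$. Each $K_n$ contains a copy of R, so it has type II₁ and can be written as $L_n\otimes M_2(\mathbb C)$. Hence

$$N_\alpha=\Big(\overline{\bigotimes_n}\,L_n\Big)\mathbin{\bar\otimes}\Big(\overline{\bigotimes_n}\,M_2(\mathbb C)\Big).$$

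Identify the second factor with R and put $\sigma_\alpha=\mathrm{id}\otimes\sigma$. This automorphism has order 3 in $\operatorname{Out}(N_\alpha)$, and $\gamma(\sigma_\alpha)=\zeta$. Define

$$N_{\alpha+1}=(N_\alpha\mathbin{\bar\otimes}R)\rtimes_{\sigma_\alpha\otimes\eta}\mathbb Z,$$

and let $w_\alpha$ be the canonical unitary. The action is outer, so $N_{\alpha+1}$ is an injective II₁ factor with separable predual, that is, a copy of R.

We check (10). Any two unital embeddings of a matrix algebra in R are unitarily conjugate. So σ agrees with an inner automorphism on the product of the first n + 1 copies of M₂(ℂ). Consequently $\sigma_\alpha$ agrees on $N_{\alpha_n}$ with $\operatorname{Ad}z_n$ for some unitary $z_n\in N_\alpha$.

Now $N_{\alpha+1}$ is generated by $N_\alpha$, the new copy of R, and $z_n^*w_\alpha$. The last two commute with $N_{\alpha_n}$, which is complemented in $N_\alpha$. So $N_{\alpha_n}$ is complemented in $N_{\alpha+1}$ for every n, and (10) follows by transitivity.

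Let N be the tracial closure of the whole chain. As in (4), $N=\bigcup_{\alpha<\omega_1}N_\alpha$. It is an injective II₁ factor of density character ℵ₁, and each $N_{\alpha+1}$ is complemented in N.

**Lemma 7.** Let α be a nonzero limit ordinal, and let z ∈ N be a unitary normalizing $N_\alpha$. Then the class of $\operatorname{Ad}z|_{N_\alpha}$ in $\operatorname{Out}(N_\alpha)$ is a power of the class of $\sigma_\alpha$.

*Proof.* Put $C=N_\alpha'\cap N$. Since $N_{\alpha+1}$ is complemented in N, the algebra N is generated by $N_\alpha$, C and $w_\alpha$. The unitary $w_\alpha$ normalizes both $N_\alpha$ and C. So the elements $w_\alpha^{-j}ca$, with j ∈ ℤ, c ∈ C and $a\in N_\alpha$, span a weakly dense \*-subalgebra of N.

Hence $\tau(zw_\alpha^{-j}ca)\ne0$ for some j, c and a. It follows that

$$b:=\mathbb E_{N_\alpha}(zw_\alpha^{-j}c)\neq0.$$

For all $d\in N_\alpha$ we have $b\,\sigma_\alpha^j(d)=(zdz^*)\,b$. Thus $b^*b$ and $bb^*$ are central in $N_\alpha$, and b is a nonzero multiple of a unitary $b_0\in N_\alpha$. Then $\operatorname{Ad}z|_{N_\alpha}=\operatorname{Ad}b_0\circ\sigma_\alpha^j$. ∎

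### 5.3. There is no anti-automorphism

Suppose that N ≅ Nᵒᵖ. Composing an anti-automorphism with the adjoint operation gives a conjugate-linear multiplicative \*-automorphism θ of N. By uniqueness of the trace, θ is isometric for ‖·‖₂.

Each $N_\beta$ is ‖·‖₂-separable. So we can choose countable ordinals β₀ < β₁ < ⋯ with

$$\theta(N_{\beta_n})\cup\theta^{-1}(N_{\beta_n})\subseteq N_{\beta_{n+1}}.$$

For the limit ordinal $\alpha=\sup_n\beta_n$ we get $\theta(N_\alpha)=N_\alpha$.

The unitary $\theta(w_\alpha)$ normalizes $N_\alpha$ and induces $\theta\sigma_\alpha\theta^{-1}$ on it. This automorphism has order 3 in $\operatorname{Out}(N_\alpha)$, and by (9) its obstruction is $\bar\zeta$. By Lemma 7 its outer class is that of $\sigma_\alpha$ or $\sigma_\alpha^{-1}$, so by (9) its obstruction is also ζ. Since $\zeta\ne\bar\zeta$, this is a contradiction. Hence N ≇ Nᵒᵖ.

By Suzuki's theorem [S, Proposition 4.2], N has a directed family of matrix subfactors with strongly dense union, so N is hyperfinite. Pass to a directed subfamily of cardinality ℵ₁ whose union is still strongly dense, and let A be the norm closure of that union.

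Then A is a unital direct limit of full matrix algebras. So it is a simple, nuclear AF algebra with a unique tracial state. Its weak closure in the tracial GNS representation is N, and its density character is ℵ₁. An anti-automorphism of A would preserve the trace and therefore extend to N. Hence A ≇ Aᵒᵖ. ∎
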